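\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\ZZ}{\mathrm{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ssup}{\mathrm{ssup}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\res}{{\restriction}}
\newcommand{\ZFC}{\mathsf{ZFC}}
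\newcommand{\GCH}{\mathsf{GCH}}

\title[Higher coherence with small coefficients]{Higher coherence on $\omega_n$ with small coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergfalk's higher walks yield, in $\ZFC$, nontrivial $n$-coherent families on $\omega_n$ with values in a free abelian group of rank $\aleph_n$. He asked whether, for a given $n>1$, $\ZFC$ also provides such families with values in $\Z$ or $\Z/2$, that is, whether it proves that $\HH^n(\omega_n;\Z)\neq0$ or $\HH^n(\omega_n;\Z/2)\neq0$. We answer this question for every $n$. For $n=2$ the answer is yes: $\HH^2(\omega_2;A)\neq0$ for every nonzero abelian group $A$. For $n\geq3$ it is no: it is consistent with $\GCH$ that, for all $n\geq3$ at once, $\HH^n(\omega_n;A)=0$ exactly when $|A|<\aleph_n$. We also show that any such simultaneous vanishing implies that $2^{\aleph_k}=\aleph_{k+1}$ for all finite $k\geq1$.
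\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the first things that Todorcevic's walks on the countable ordinals \cite{Tod} produce is a nontrivial coherent family of integer-valued functions on $\omega_1$. In the cohomological language of \cite{CoOI}, such a family shows that $\HH^1(\omega_1;\Z)\neq0$. Two features of this fact concern us here:
\begin{enumerate}
\item it requires no hypothesis beyond $\ZFC$, and
\item it remains true when $\Z$ is replaced by any nonzero abelian group, however small (see \cite[Thm.\ 3.5]{HW}).
\end{enumerate}
The first feature persists in all dimensions. It follows from work of Mitchell \cite{Mitchell} that $\HH^n(\omega_n;A)\neq0$ for some $A$, and Bergfalk \cite{TFOA,HW} has extended the walks apparatus so as to exhibit witnesses: by \cite[Thm.\ 9.2]{HW}, the fiber maps of his function $r_2^n$ form a nontrivial $n$-coherent family on $\omega_n$. These maps take values in a free abelian group of rank $\aleph_n$, and the proof of their nontriviality uses the size of this group.

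Whether both features persist together is the principal problem left open in \cite{HW}. Question 11.2 there asks, for each $n>1$, whether $\ZFC$ proves that $\HH^n(\omega_n;\Z)\neq0$ or that $\HH^n(\omega_n;\Z/2)\neq0$. Nonvanishing with integer coefficients has been derived from additional hypotheses, such as $V=L$ \cite{CoOI}. In the neighboring study of derived limits it has been derived from weak diamonds and related guessing principles \cite{VV,CLH,Bannister,Casarosa}. Lambie-Hanson and Marun \cite{LHM} have since extended higher walks to larger cardinals, again with large coefficient groups, and they record the problem as open. To our knowledge, it had not been decided for any $n>1$.

It turns out that the answer depends on $n$. In dimension two, the theorem of \cite{HW} can be improved as far as possible.

\begin{thmA}
$\HH^2(\omega_2;A)\neq0$ for every nonzero abelian group $A$. In particular, there are nontrivial $2$-coherent families on $\omega_2$ with values in $\Z$ and with values in $\Z/2$.
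\end{thmA}

In higher dimensions the same conclusion follows from a failure of $\GCH$.

\begin{thmB}
Let $n\geq3$ and let $A$ be a nonzero abelian group. If $2^{\aleph_{n-2}}>\aleph_{n-1}$, or if $|A|\geq\aleph_n$, then $\HH^n(\omega_n;A)\neq0$.
\end{thmB}

It does not follow from $\ZFC$, and the remaining cases may be settled independently of one another.

\begin{thmC}
Assume $\GCH$ and let $X\subseteq\omega\setminus3$. There is a forcing extension, with the same cardinals and satisfying $\GCH$, in which for all $n\geq1$ and all nonzero abelian groups $A$,
$$\HH^n(\omega_n;A)=0\quad\text{if and only if}\quad n\in X\text{ and }|A|<\aleph_n.$$
\end{thmC}

Thus, if $\ZFC$ is consistent, then for $n\geq1$ it proves $\HH^n(\omega_n;\Z)\neq0$ exactly when $n\leq2$, and likewise for $\Z/2$. For $n\geq3$, the size of the codomain in \cite[Thm.\ 9.2]{HW} cannot be reduced in $\ZFC$. Theorem B also shows that the cardinal arithmetic of Theorem C is largely forced on us: if $\HH^n(\omega_n;\Z)=0$ for all $n\geq3$, then $2^{\aleph_k}=\aleph_{k+1}$ for all $1\leq k<\omega$.

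Behind all three theorems is a connection with ladder system uniformization. Roughly, the vanishing of $\HH^n(\omega_n;A)$ allows us to uniformize colorings of club ladders on $S^n_{n-1}$ at the points of cofinality $\omega_{n-2}$. When $n=2$ these are all the limit points of the ladders. When $n\geq3$, the points of cofinality $\omega$ are left free. Two lines of earlier work, corresponding to these two cases, have guided our proofs.
\begin{enumerate}
\item Shelah showed, under $\mathsf{CH}$, that no club ladder system on $S^2_1$ has the club uniformization property \cite[Appendix, \S3]{PIF}; see also \cite{Sh1036}. The use of $\omega$ successive uniformizations in Section \ref{subsect:descent} is modeled on his argument. We add the passage from cohomology to uniformization, and a coding that makes $\mathsf{CH}$ unnecessary.
\item Shelah also showed that $\GCH$ is consistent with uniformization for suitable ladder systems on $S^2_1$ (see \cite{SK,Sh587}). Ros\l anowski and Shelah \cite{RS} and Eisworth \cite{Eisworth} preserve $\lambda^+$ in $\lambda$-support iterations by using a diamond on $\lambda$ to guide a fusion, and Eisworth's example is uniformization on a stationary, costationary part of each ladder. Lemma \ref{lem:onemodel} uses this technique. The tower of models which then excludes new $\lambda$-sequences is in the spirit of Shelah's methods for adding no reals \cite[Ch.\ V]{PIF}.
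\end{enumerate}

\section{The plan of the paper}

Section \ref{sect:cochains} recasts coherent families as cocycles and collects what we need about extending their trivializations. Theorem A is proved in Section \ref{sect:omega2}, Theorem B in Section \ref{sect:above}, and Theorem C in Section \ref{sect:forcing}. No knowledge of walks is needed before Section \ref{sect:conclusion}, where we note the consequences for higher rho functions and pose two questions.

\subsection{Notational conventions}
For a set $X$ of ordinals, $\cf(X)$ is the cofinality of its ordertype, so that $\cf(X)\leq1$ if $X$ is empty or has a maximum. We put $\ssup(X)=\sup\{\alpha+1\mid\alpha\in X\}$ and $S^n_k=\{\alpha<\omega_n\mid\cf(\alpha)=\omega_k\}$. Elements of $[X]^{k+1}$ are written as increasing tuples $\vec\alpha=(\alpha_0,\dots,\alpha_k)$, and $\vec\alpha^i$ is the result of omitting $\alpha_i$. All groups are abelian, and $A^{(I)}$ is the group of finitely supported functions from $I$ to $A$. We identify such a function with the finite set of its nonzero entries.

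A forcing is \emph{$\lambda$-closed} if its decreasing sequences of length less than $\lambda$ have lower bounds. For the basic theory of iterations, see \cite{Baumgartner}.

\section{Cocycles and their trivializations}\label{sect:cochains}

\subsection{Classical facts}

\begin{definition}
Let $X$ be a set of ordinals and $A$ a group. For $k\geq0$, let $\CC^k(X;A)$ be the group of functions $c$ assigning to each $\vec\alpha\in[X]^{k+1}$ an element $c(\vec\alpha)$ of $A^{(\alpha_0)}$. Let $\CC^{-1}(X;A)=A^{(\ssup X)}$. The differential is
$$dc(\vec\alpha)=\sum_{i}(-1)^i\,c(\vec\alpha^i)\res\alpha_0,$$
which for $c\in\CC^{-1}(X;A)$ means that $dc(\alpha)=c\res\alpha$. For $k\geq0$, write $\ZZ^k(X;A)$ for the cocycles and $\HH^k(X;A)$ for the cohomology of this complex. If $f$ is a cocycle on a superset of $X$, a \emph{trivialization of $f$ on $X$} is a cochain $g$ on $X$ with $dg=f\res X$.
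\end{definition}

Here $f\res X$ is the restriction of $f$ to tuples from $X$. The term in degree $-1$ affects only $\HH^0$. A $0$-cocycle has the form $\alpha\mapsto\zeta\res\alpha$, where $\zeta:\sup X\to A$ has finite support below each $\alpha\in X$, and it is a coboundary exactly when $\zeta$ has finite support. Hence $\HH^0(X;A)$ is zero if $\cf(X)\leq1$, and is nonzero if $\cf(X)=\omega$ and $A\neq0$.

For $n\geq1$, our $\HH^n(\omega_n;A)$ is the group studied in \cite{CoOI,HW}. To see this, let $\widehat\CC$ be the complex in which $c(\vec\alpha)$ may be any function $\alpha_0\to A$. It is the product, over $\xi<\omega_n$, of the cochain complexes of the full simplices on the intervals $(\xi,\omega_n)$, so it is exact in positive degrees. Consequently $\Phi\mapsto d\Phi$ identifies the mod finite $n$-coherent families, modulo the trivial ones, with $\HH^n(\omega_n;A)$. By \cite[\S2]{CoOI} and \cite[Thm.\ 3.2]{HW}, this group is isomorphic to its counterpart for the modulus of locally constant functions, and to the sheaf cohomology of $\omega_n$ with constant coefficients $A$.

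The next three lemmas are well known, the third being due to Goblot \cite{Goblot}. We include their short proofs.

\begin{lemma}\label{lem:extend}
Let $X\subseteq Y$, and let $g$ and $g^*$ trivialize $f$ on $X$ and $Y$ respectively. If $g-g^*\res X$ is a coboundary, then $g$ extends to a trivialization of $f$ on $Y$.
\end{lemma}
\begin{proof}
Write $g-g^*\res X=dh$, extend $h$ by zero to a cochain $\bar h$ on $Y$, and take $g^*+d\bar h$.
\end{proof}

\begin{lemma}\label{lem:cofinal}
Let $X$ be cofinal in $Y$ and $k\geq0$. Every $k$-cocycle on $X$ extends to one on $Y$, and a $k$-cocycle on $Y$ whose restriction to $X$ is a coboundary is itself a coboundary.
\end{lemma}
\begin{proof}
For $k=0$ use the description above. For $k\geq1$, put $r\alpha=\min(X\setminus\alpha)$ for $\alpha\in Y$, and let cochains take the value zero on nondecreasing tuples with a repetition. Then $r^*c(\vec\alpha)=c(r\alpha_0,\dots,r\alpha_k)\res\alpha_0$ commutes with $d$ and extends cochains from $X$ to $Y$. The prism operator
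$$Kc(\alpha_0,\dots,\alpha_{k-1})=\sum_{j<k}(-1)^jc(\alpha_0,\dots,\alpha_j,r\alpha_j,\dots,r\alpha_{k-1})$$
satisfies $dKc+Kdc=r^*(c\res X)-c$, which gives the second assertion.
\end{proof}

\begin{lemma}\label{lem:goblot}
If $k\geq0$ and $\cf(X)<\omega_k$, then $\HH^k(X;A)=0$.
\end{lemma}
\begin{proof}
The case $k=0$ was noted above, and Lemma \ref{lem:cofinal} covers all sets with a maximum. We proceed by induction on $k\geq1$. By Lemma \ref{lem:cofinal} we may assume that $X$ has ordertype at most $\omega_{k-1}$. We trivialize $f\in\ZZ^k(X;A)$ by recursion on the initial segments of $X$, taking unions at limits. If $\alpha\in X$, then $f$ is trivial on $X\cap(\alpha+1)$, and $\HH^{k-1}(X\cap\alpha;A)=0$ by the induction hypothesis. So Lemma \ref{lem:extend} extends any trivialization on $X\cap\alpha$ to $X\cap(\alpha+1)$.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $k\geq1$.
\begin{enumerate}
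\item Suppose that $\alpha\leq\gamma$ are ordinals with $\cf(\alpha)<\omega_k$ and $\cf(\gamma)\leq\omega_k$. If $f\in\ZZ^{k+1}(\gamma;A)$, then every trivialization of $f$ on $\alpha$ extends to one on $\gamma$.
\item $\HH^k(\omega_k;A)\cong\HH^k(\omega_k;A^{(\omega_{k-1})})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) follows from Lemmas \ref{lem:extend} and \ref{lem:goblot}. For (2), let $\lambda=\omega_{k-1}$. The isomorphisms $A^{(\lambda\cdot\alpha)}\cong(A^{(\lambda)})^{(\alpha)}$ commute with restrictions, so the right-hand side is the $k$th cohomology of $\{\lambda\cdot\alpha\mid\alpha<\omega_k\}$ with coefficients in $A$. Now apply Lemma \ref{lem:cofinal}.
\end{proof}

\subsection{Prescribing trivializations}

For $k\geq0$, a cochain $c\in\CC^k(\gamma;A)$, and $\beta<\gamma$, define the \emph{section} $c[\beta]\in\CC^{k-1}(\beta;A)$ by $c[\beta](\vec\alpha)=c(\vec\alpha,\beta)$. When $k=0$ this means that $c[\beta]=c(\beta)$. Directly from the definition of $d$,
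\begin{equation}\label{eq:section}
(dc)[\beta]=d(c[\beta])+(-1)^{k+1}\,c\res\beta.
\end{equation}

\begin{lemma}\label{lem:prescribe}
Let $k\geq1$, $\cf(\gamma)=\omega_k$, and $f\in\ZZ^{k+1}(\gamma;A)$. Let $C$ be a club in $\gamma$ whose members have cofinality less than $\omega_k$. Suppose that, for each $\beta\in C$, the set $\mathcal X_\beta\subseteq\CC^{k-1}(\beta;A)$ meets every coset of $\ZZ^{k-1}(\beta;A)$. Then $f$ has a trivialization $e$ on $\gamma$ with $e[\beta]\in\mathcal X_\beta$ for all $\beta\in C$.
\end{lemma}
\begin{proof}
We define $e\res\beta$ by recursion on $\beta\in C$, starting with any trivialization on $\min C$ and taking unions at limits. Given $e\res\beta$, extend it to $\beta+1$ by Lemma \ref{lem:basic}(1). By \eqref{eq:section}, adding a cocycle to $e[\beta]$ leaves us with a trivialization on $\beta+1$, so we may arrange that $e[\beta]\in\mathcal X_\beta$. Then extend to the next member of $C$ by Lemma \ref{lem:basic}(1) again.
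\end{proof}

The following lemma is the only way in which we use a vanishing hypothesis. The recursion in its proof is the usual one for building coherent families; compare \cite[\S9.1]{HW}.

\begin{lemma}\label{lem:vanishing}
Let $n\geq2$ and suppose that $\HH^n(\omega_n;A)=0$. For each $\gamma\in S^n_{n-1}$ and $f\in\ZZ^n(\gamma;A)$, let $e(\gamma,f)$ be a trivialization of $f$ on $\gamma$. Then there is a $g\in\CC^{n-1}(\omega_n;A)$ such that, for every $\gamma\in S^n_{n-1}$, the cochain $e^\gamma=e(\gamma,dg\res\gamma)$ satisfies
$$e^\gamma-g\res\gamma=dh^\gamma\quad\text{for some }h^\gamma\in\CC^{n-2}(\gamma;A).$$
\end{lemma}
\begin{proof}
We define $f\in\ZZ^n(\omega_n;A)$ by recursion. Given the cocycle $f\res\gamma$, let $e^\gamma$ be $e(\gamma,f\res\gamma)$ if $\gamma\in S^n_{n-1}$, and any trivialization of $f\res\gamma$ otherwise; one exists by Lemma \ref{lem:goblot}. Put $f[\gamma]=(-1)^ne^\gamma$. By \eqref{eq:section}, $f\res(\gamma+1)$ is a cocycle. By hypothesis $f=dg$ for some $g$, and \eqref{eq:section} gives $(-1)^ne^\gamma=d(g[\gamma])+(-1)^ng\res\gamma$. Take $h^\gamma=(-1)^ng[\gamma]$.
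\end{proof}

We will work with groups $B$ for which an isomorphism $B\cong B^{(\omega_k)}$ has been fixed, such as $B=A^{(\omega_k)}$. We then write $\pi_j:B\to B$, for $j<\omega_k$, for the coordinate projections, and apply them to cochains value by value. They commute with $d$. Since each has a homomorphic right inverse, each maps $\ZZ^l(X;B)$ onto itself. For any single $b\in B$, we have $\pi_jb=0$ for all but finitely many $j$.

\section{Nontriviality on $\omega_2$}\label{sect:omega2}

Let $S=S^2_1$. For $0<\alpha<\omega_2$ fix a surjection $\sigma_\alpha:\omega_1\to\alpha$, and for $j<\omega_1$ put
$$N(\alpha,j)=\{\sigma_\alpha(a)\mid a<j\},\qquad N(0,j)=\varnothing.$$
For $\gamma\in S$ let $\beta(\gamma,j)=\sup N(\gamma,j)$, and fix a club $E_\gamma\subseteq\omega_1$ of limit ordinals $j$ such that $N=N(\gamma,j)$ has the following properties:
\begin{enumerate}
\item[(E1)] $N$ has no maximum, and $\beta(\gamma,i)<\beta(\gamma,j)$ for all $i<j$;
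\item[(E2)] $N\cap\alpha=N(\alpha,j)$ for all $\alpha\in N$;
\item[(E3)] $\ssup(N\cap\alpha)=\alpha$ for all $\alpha\in N\setminus S$.
\end{enumerate}
Such a club exists, since these properties hold whenever $j=M\cap\omega_1$ for a countable $M\prec H(\omega_3)$ containing $\gamma$ and $\langle\sigma_\alpha\mid0<\alpha<\omega_2\rangle$. The map $j\mapsto\beta(\gamma,j)$, for $j\in E_\gamma$, enumerates a club in $\gamma$ of ordinals of cofinality $\omega$.

\begin{definition}
Let $\langle F_\gamma\mid\gamma\in S\rangle$ be a sequence of clubs $F_\gamma\subseteq E_\gamma$. With respect to this sequence, $\gamma,\gamma'\in S$ \emph{collide at $j$} if $\gamma\neq\gamma'$, $j\in F_\gamma\cap F_{\gamma'}$, and $N(\gamma,j)=N(\gamma',j)$.
\end{definition}

\subsection{From triviality to uniformization}

\begin{lemma}\label{lem:unif}
Suppose that $\HH^2(\omega_2;A)=0$ for some $A\neq0$. Then for any colorings $c_\gamma:\omega_1\to{}^\omega2$ $(\gamma\in S)$ there are clubs $F_\gamma\subseteq E_\gamma$ such that:
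\begin{enumerate}
\item[(a)] if $\gamma$ and $\gamma'$ collide at $j$, then $c_\gamma(j)=c_{\gamma'}(j)$;
\item[(b)] for every choice of $j_\gamma\in F_\gamma$ $(\gamma\in S)$, there are $\gamma$ and $\gamma'$ with $j_\gamma=j_{\gamma'}$ which collide at $j_\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B=A^{(\omega_1)}$, so that $\HH^2(\omega_2;B)=0$ by Lemma \ref{lem:basic}(2). Fix an isomorphism $B\cong B^{(\omega_1)}$. As $B$ is uncountable, for each $\beta<\omega_2$ we may fix an injection $\code_\beta:\beta\times{}^{<\omega}2\to B$. For each nonempty countable $N\subseteq\omega_2$ without a maximum, fix a strictly increasing sequence $\langle\alpha^N_m\mid m<\omega\rangle$ of members of $N$ which is cofinal in $N$.

Given $\gamma\in S$ and $j\in E_\gamma$, abbreviate $N=N(\gamma,j)$, $\beta=\beta(\gamma,j)$ and $\alpha_m=\alpha_m^N$. Consider the set of $x\in\CC^0(\beta;B)$ such that
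\begin{equation}\label{eq:code}
\pi_j\big(x(\alpha_{m+1})(\alpha_m)\big)=\code_\beta(\alpha_{m+2},\,c_\gamma(j)\res m)\qquad\text{for all }m<\omega.
\end{equation}
This set meets every coset of $\ZZ^0(\beta;B)$. Indeed, any $\zeta:\beta\to B$ supported on $\{\alpha_m\mid m<\omega\}$ defines a $0$-cocycle, and adding this cocycle to $x$ changes $x(\alpha_{m+1})(\alpha_m)$ by $\zeta(\alpha_m)$. So by Lemma \ref{lem:prescribe}, every $f\in\ZZ^2(\gamma;B)$ has a trivialization $e(\gamma,f)$ whose section at $\beta(\gamma,j)$ satisfies \eqref{eq:code} for each $j\in E_\gamma$. Let $g$, $e^\gamma$ and $h^\gamma$ be given by Lemma \ref{lem:vanishing}. Then
\begin{equation}\label{eq:compare}
e^\gamma(\alpha,\beta)-g(\alpha,\beta)=h^\gamma(\beta)\res\alpha-h^\gamma(\alpha)\qquad(\alpha<\beta<\gamma).
\end{equation}

Let $F_\gamma$ be the club of those $j\in E_\gamma$ such that $\pi_lh^\gamma(\alpha)=0$ for all $\alpha\in N(\gamma,j)$ and all $l\geq j$. For $j\in F_\gamma$, keeping the abbreviations above, choose $m(\gamma,j)$ so that the finite support of $h^\gamma(\beta)$ lies below $\alpha_{m(\gamma,j)}$. Take $\alpha=\alpha_{m+1}$ in \eqref{eq:compare}, evaluate at $\alpha_m$, and apply $\pi_j$. If $m\geq m(\gamma,j)$, both terms on the right vanish. Hence
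\begin{equation}\label{eq:decode}
\pi_j\big(g(\alpha_{m+1},\beta)(\alpha_m)\big)=\code_\beta(\alpha_{m+2},\,c_\gamma(j)\res m)\qquad\text{for all }m\geq m(\gamma,j).
\end{equation}

If $\gamma$ and $\gamma'$ collide at $j$, they determine the same $N$, $\beta$ and $\alpha_m$. So \eqref{eq:decode} gives $c_\gamma(j)\res m=c_{\gamma'}(j)\res m$ for all large $m$. This proves (a).

For (b), the Pressing Down Lemma gives a $\beta$ such that $\beta(\gamma,j_\gamma)=\beta$ for $\aleph_2$ many $\gamma$. For these $\gamma$, the tuple $(j_\gamma,m,\alpha_m,\alpha_{m+1})$ with $m=m(\gamma,j_\gamma)$ takes at most $\aleph_1$ values. Choose $\gamma\neq\gamma'$ with the same tuple, and let $j=j_\gamma=j_{\gamma'}$. By \eqref{eq:decode}, from the index $m$ onward any two consecutive terms $\alpha_l,\alpha_{l+1}$ determine $\alpha_{l+2}$, by a rule depending only on $g$, $\beta$ and $j$. So the sequences attached to $N(\gamma,j)$ and $N(\gamma',j)$ agree from $m$ onward. By (E2), both sets equal $\bigcup_{l\geq m}N(\alpha_l,j)$.
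\end{proof}

\subsection{The failure of uniformization}\label{subsect:descent}

\begin{proof}[Proof of Theorem A]
Suppose that $\HH^2(\omega_2;A)=0$ for some $A\neq0$. We define clubs $F^k_\gamma\subseteq E_\gamma$, for $\gamma\in S$, by recursion on $k<\omega$. Let $\langle F^0_\gamma\mid\gamma\in S\rangle$ be given by Lemma \ref{lem:unif} for any colorings.

Suppose that the clubs $F^k_\gamma$ have been defined. For $j<\omega_1$, let $\nu=\min(F^k_\gamma\setminus(j+1))$ and form the triple
$$\big(\nu,\ \{(a,b)\in\nu\times\nu\mid\sigma_\gamma(a)<\sigma_\gamma(b)\},\ \{a<\nu\mid\sigma_\gamma(a)\in S\}\big).$$
There are only $2^{\aleph_0}$ triples consisting of a countable ordinal, a binary relation on it, and a subset of it. Fix once and for all an injection of these into ${}^\omega2$, and let $c^k_\gamma(j)$ be the image of the displayed triple. Let $F^{k+1}_\gamma$ be a club contained in each of the following:
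\begin{enumerate}
\item $F^k_\gamma$;
\item the $\gamma$th club given by Lemma \ref{lem:unif} for the colorings $\langle c^k_\delta\mid\delta\in S\rangle$;
\item the diagonal intersection $\{j\mid j\in F^k_\delta\text{ for all }\delta\in S\cap N(\gamma,j)\}$.
\end{enumerate}

Put $F_\gamma=\bigcap_kF^k_\gamma$. From now on, collisions refer to these clubs. By (3),
\begin{equation}\label{eq:inherit}
j\in F_\gamma\text{ and }\delta\in S\cap N(\gamma,j)\quad\text{imply}\quad j\in F_\delta.
\end{equation}
Applying Lemma \ref{lem:unif}(b) to the clubs $F^0_\gamma$ with $j_\gamma=\min F_\gamma$, we see that a collision exists. Let $\gamma$ be the least ordinal which takes part in a collision, say with $\gamma'$. The set of $j$ at which $\gamma$ and $\gamma'$ collide is closed in $\omega_1$. It is bounded, since otherwise $\gamma=\bigcup_jN(\gamma,j)=\bigcup_jN(\gamma',j)=\gamma'$. Let $j$ be its maximum.

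By (2), $c^k_\gamma(j)=c^k_{\gamma'}(j)$ for every $k$. In particular, $F^k_\gamma$ and $F^k_{\gamma'}$ have the same least element $\nu_k$ above $j$. The sequence $\langle\nu_k\rangle$ is nondecreasing, and its supremum $j^*>j$ belongs to $F_\gamma\cap F_{\gamma'}$. The other two components of the triples show that
$$\tau:\sigma_\gamma(a)\mapsto\sigma_{\gamma'}(a)\qquad(a<j^*)$$
is a well-defined order isomorphism from $N(\gamma,j^*)$ onto $N(\gamma',j^*)$, and that $\alpha\in S$ if and only if $\tau(\alpha)\in S$.

By the maximality of $j$, the map $\tau$ is not the identity. Let $\delta$ be the least ordinal that it moves, and let $\delta'=\tau(\delta)$. Then
\begin{equation}\label{eq:samepast}
N(\gamma,j^*)\cap\delta=N(\gamma',j^*)\cap\delta'.
\end{equation}
If $\delta\notin S$, then $\delta'\notin S$, and (E3) and \eqref{eq:samepast} give $\delta=\delta'$, which is false. So $\delta,\delta'\in S$. Now $j^*\in F_\delta\cap F_{\delta'}$ by \eqref{eq:inherit}, and $N(\delta,j^*)=N(\delta',j^*)$ by (E2) and \eqref{eq:samepast}. Thus $\delta$ and $\delta'$ collide at $j^*$. As $\delta<\gamma$, this contradicts the choice of $\gamma$.
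\end{proof}

\section{Nontriviality above $\omega_2$}\label{sect:above}

Let $k\geq1$ and $\cf(\gamma)=\omega_k$. A \emph{ladder} on $\gamma$ is a continuous, strictly increasing, cofinal sequence $\langle\beta_j\mid j<\omega_k\rangle$ in $\gamma$ such that $\beta_j$ is a successor ordinal whenever $j$ is not a limit. Given a ladder, write $R_j=\{\beta_i\mid i<j\}$. For limit $j$, this is a club in $\beta_j$.

\begin{lemma}\label{lem:fresh}
In this situation, let $B\cong B^{(\omega_k)}$ and $h\in\CC^{k-1}(\gamma;B)$. For club many $j<\omega_k$, the restriction of $\pi_j(dh)[\beta_j]$ to $R_j$ is a coboundary.
\end{lemma}
\begin{proof}
For club many limit $j$, the cochain $\pi_jh$ vanishes on all tuples from $R_j$. For such $j$, by \eqref{eq:section}, $\pi_j(dh)[\beta_j]$ agrees on $R_j$ with $d(\pi_jh[\beta_j])$.
\end{proof}

We will twice use the following observation. Let $K$ and $Z$ be subgroups of a group $C$, and let $\nu$ be a nonzero cardinal with $\nu\leq|Z/(Z\cap K)|$. Then
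\begin{equation}\tag{$\dagger$}\label{eq:chi}
\begin{gathered}
\text{some }\chi:C\to\nu\text{ is constant on each coset of }K\\
\text{and maps each coset of }Z\text{ onto }\nu.
\end{gathered}
\end{equation}
Indeed, the cosets of $(Z+K)/K$ partition $C/K$ into sets of size at least $\nu$, and we may map each of them onto $\nu$.

The next lemma is a quantitative form of the large-coefficient argument of \cite[\S9.1]{HW}.

\begin{lemma}\label{lem:count}
If $k\geq1$, $\cf(\gamma)=\omega_k$, and $0\neq B\cong B^{(\omega_k)}$, then $|\HH^k(\gamma;B)|\geq2^{\aleph_k}$.
\end{lemma}
\begin{proof}
Fix a ladder on $\gamma$ and let $T=S^k_{k-1}$. For $j\in T$ we have $\HH^{k-1}(\beta_j;B)\neq0$. If $k=1$ this follows from our description of $\HH^0$, and if $k>1$ it follows by induction, since $B\cong B^{(\omega_{k-1})}$ as well.

Let $K_j$ be the group of cochains in $\CC^{k-1}(\beta_j;B)$ whose restriction to $R_j$ is a coboundary. By Lemma \ref{lem:cofinal}, the cocycles in $K_j$ are just the coboundaries. So we may choose $\chi_j:\CC^{k-1}(\beta_j;B)\to2$ as in \eqref{eq:chi} for $K_j$ and $\ZZ^{k-1}(\beta_j;B)$. For each $c:T\to2$, Lemma \ref{lem:prescribe} with $f=0$ gives an $e^c\in\ZZ^k(\gamma;B)$ such that $\chi_j(\pi_je^c[\beta_j])=c(j)$ for all $j\in T$.

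If $e^c-e^{c'}$ is a coboundary, then by Lemma \ref{lem:fresh} the functions $c$ and $c'$ differ only on a nonstationary set. Since $T$ splits into $\aleph_k$ stationary sets, the cocycles $e^c$ represent at least $2^{\aleph_k}$ classes.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose first that $2^{\aleph_{n-2}}\geq\aleph_n$ and that $\HH^n(\omega_n;A)=0$. Let $B=A^{(\omega_{n-1})}$, so that $\HH^n(\omega_n;B)=0$, and fix an isomorphism $B\cong B^{(\omega_{n-1})}$.

For $\beta\in S^n_{n-2}$, let $K_\beta$ consist of the cochains in $\CC^{n-2}(\beta;B)$ whose restriction to some club of $\beta$ is a coboundary. This is a subgroup because $\cf(\beta)>\omega$, and by Lemma \ref{lem:cofinal} the cocycles in it are just the coboundaries. By Lemma \ref{lem:count}, $|\HH^{n-2}(\beta;B)|\geq\aleph_n$. So we may choose $\chi_\beta:\CC^{n-2}(\beta;B)\to\omega_n$ as in \eqref{eq:chi} for $K_\beta$ and $\ZZ^{n-2}(\beta;B)$.

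For $\gamma\in S^n_{n-1}$, fix a ladder $\langle\beta^\gamma_j\mid j<\omega_{n-1}\rangle$ on $\gamma$. By Lemma \ref{lem:prescribe}, each $f\in\ZZ^n(\gamma;B)$ has a trivialization $e=e(\gamma,f)$ such that
$$\chi_\beta(\pi_je[\beta])=\gamma\qquad\text{whenever }j\in S^{n-1}_{n-2}\text{ and }\beta=\beta^\gamma_j.$$
Let $g$, $e^\gamma$ and $h^\gamma$ be given by Lemma \ref{lem:vanishing}. By Lemma \ref{lem:fresh} applied to $h^\gamma$, there is a $j\in S^{n-1}_{n-2}$ such that $\pi_je^\gamma[\beta]-\pi_jg[\beta]\in K_\beta$ for $\beta=\beta^\gamma_j$. Thus every $\gamma\in S^n_{n-1}$ equals $\chi_\beta(\pi_jg[\beta])$ for some $\beta<\gamma$ and $j<\omega_{n-1}$. By the Pressing Down Lemma, a single pair $(\beta,j)$ serves for stationarily many $\gamma$, which is absurd.

Suppose next that $|A|\geq\aleph_n$. We claim that $A$ has a quotient $B\neq0$ with $B\cong B^{(\omega_n)}$; the group theory used here may be found in \cite{Fuchs}. The size of an uncountable abelian group is the sum of its torsion-free rank and its $p$-ranks, so $A$ contains $\Z^{(\omega_n)}$ or some $(\Z/p)^{(\omega_n)}$. In either case, for some prime $p$, a subgroup of $A$ maps onto the socle of $\Z(p^\infty)^{(\omega_n)}$. The latter group is divisible, so this map extends to $A$, and its image $G$ is a $p$-group of size $\aleph_n$. Let $G_0$ be a basic subgroup of $G$. If $|G_0|=\aleph_n$, then $G/pG\cong G_0/pG_0\cong(\Z/p)^{(\omega_n)}$. Otherwise $G/G_0\cong\Z(p^\infty)^{(\omega_n)}$. This proves the claim.

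A short exact sequence of coefficient groups induces a short exact sequence of cochain complexes, and $\HH^{n+1}(\omega_n;\,\cdot\,)=0$ by Lemma \ref{lem:goblot}. Hence $\HH^n(\omega_n;A)$ maps onto $\HH^n(\omega_n;B)$, which is nonzero by Lemma \ref{lem:count}.
\end{proof}

For Theorem C we also need the following instance of the familiar diamond argument (compare \cite{CoOI,VV}).

\begin{proposition}\label{prop:diamond}
If $n\geq2$ and $\diamondsuit(S^n_{n-1})$ holds, then $\HH^n(\omega_n;A)\neq0$ for every nonzero $A$ with $|A|<\aleph_n$.
\end{proposition}
\begin{proof}
Let $B=A^{(\omega_{n-1})}$. As $|B|<\aleph_n$, the diamond gives cochains $g^\gamma\in\CC^{n-1}(\gamma;B)$, for $\gamma\in S^n_{n-1}$, such that every $g\in\CC^{n-1}(\omega_n;B)$ restricts to some $g^\gamma$. By Lemma \ref{lem:count}, $\HH^{n-1}(\gamma;B)\neq0$. So for $f\in\ZZ^n(\gamma;B)$ we may choose a trivialization $e(\gamma,f)$ such that $e(\gamma,f)-g^\gamma$ is not a coboundary. No $g$ then satisfies the conclusion of Lemma \ref{lem:vanishing}. Hence $\HH^n(\omega_n;B)\neq0$, and Lemma \ref{lem:basic}(2) completes the proof.
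\end{proof}

\section{Triviality}\label{sect:forcing}

Most of this section is devoted to the following theorem.

\begin{theorem}\label{thm:single}
Assume $\GCH$ and let $n\geq3$. There is an $\omega_{n-1}$-closed forcing, with a dense subset of size at most $\aleph_{n+1}$, which adds no $\omega_{n-1}$-sequences of ordinals, preserves cardinals and $\GCH$, and forces that $\HH^n(\omega_n;A)=0$ whenever $|A|<\aleph_n$.
\end{theorem}

Until its proof is complete, we assume $\GCH$, fix $n\geq3$, and write
$$\lambda=\omega_{n-1},\qquad\kappa=\omega_n,\qquad W=\{i<\lambda\mid\cf(i)=\omega\}.$$
Gregory \cite{Gregory} proved that if $\mu^{\aleph_0}=\mu$ and $2^\mu=\mu^+$, then diamond holds on the ordinals of cofinality $\omega$ below $\mu^+$. Taking $\mu=\omega_{n-2}$, we obtain $\diamondsuit(W)$.

\subsection{Trivializing one cocycle}

Let $A$ be a group whose underlying set is a subset of $\lambda$, and let $f\in\ZZ^n(\kappa;A)$. The conditions of $\QQ_f$ are the trivializations $x$ of $f$ on ordinals $\alpha<\kappa$ with $\cf(\alpha)<\lambda$. We regard $\alpha$ as part of the data and call it the \emph{height} $\hgt(x)$. Conditions are ordered by extension, the trivial condition being that of height $0$. The union of a chain of fewer than $\lambda$ conditions is a condition, so $\QQ_f$ is $\lambda$-closed. By Lemma \ref{lem:basic}(1), every condition has extensions of arbitrarily large height below $\kappa$. So $\QQ_f$ adds a trivialization of $f$ on $\kappa$.

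The union of a chain of length $\lambda$ need not extend to a condition. By Lemmas \ref{lem:extend} and \ref{lem:cofinal}, it does extend if it agrees on a cofinal set with some trivialization on a larger ordinal. The next lemma lets us maintain such an agreement.

\begin{lemma}\label{lem:amalgam}
Let $x\in\QQ_f$ have height $\alpha$, and let $g^*$ trivialize $f$ on an ordinal greater than $\alpha$. Suppose that $R\subseteq\alpha$, that $x\res R=g^*\res R$, and that either $R$ is cofinal in $\alpha$ or $\cf(R)\leq\omega$. Then $x$ has an extension of height $\alpha+1$ which agrees with $g^*$ on $R\cup\{\alpha\}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:goblot}, $x-g^*\res\alpha=dh$ for some $h\in\CC^{n-2}(\alpha;A)$. Then $h\res R$ is a cocycle, and we claim that it extends to a cocycle $z$ on $\alpha$. If $R$ is cofinal in $\alpha$, this is Lemma \ref{lem:cofinal}. If $\cf(R)\leq\omega$, then $\cf(R)<\omega_{n-2}$ because $n\geq3$. So $h\res R$ is a coboundary by Lemma \ref{lem:goblot}, and coboundaries always extend.

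Let $\bar h$ be the extension by zero of $h-z$ to $\alpha+1$. It vanishes on all tuples from $R\cup\{\alpha\}$, so $g^*\res(\alpha+1)+d\bar h$ is as required.
\end{proof}

\subsection{Iterations}

Consider an iteration $\langle\PP_\eta,\dot\QQ_\eta\mid\eta<\zeta\rangle$, with supports of size at most $\lambda$ and limit $\PP_\zeta$, in which each $\dot\QQ_\eta$ names $\QQ_{f_\eta}$ for some cocycle $f_\eta$ as above. For $p\in\PP_\zeta$, each $p(\eta)$ is a name which the trivial condition forces into $\dot\QQ_\eta$. Every $\PP_\eta$ is $\lambda$-closed, with lower bounds given by coordinatewise unions.

\begin{theorem}\label{thm:distributive}
$\PP_\zeta$ adds no $\lambda$-sequences of ordinals.
\end{theorem}

We argue by induction on $\zeta$, so assume the theorem for all $\PP_\eta$ with $\eta<\zeta$. In the corresponding extensions $V[G_\eta]$, then, $\lambda$ and $\kappa$ are still $\omega_{n-1}$ and $\omega_n$, and $\QQ_\eta\subseteq H(\kappa)^V$. Fix a well-ordering $\lhd$ of $H(\kappa)^V$ and a large regular $\theta$. Call $M\prec H(\theta)$ \emph{suitable} if $|M|=\lambda$, $M$ is closed under sequences of length less than $\lambda$, and $M$ contains $\lhd$ and the iteration. For such $M$ we have $\lambda\subseteq M$, and $M\cap\kappa$ is an ordinal of cofinality $\lambda$. Since $\lambda^{<\lambda}=\lambda$, every element of $H(\theta)$ belongs to a suitable model.

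\begin{lemma}\label{lem:onemodel}
Let $M$ be suitable, $p\in M\cap\PP_\zeta$, and $U=M\cap\zeta$. There are a condition $q\leq p$ and $\PP_\eta$-names $\dot t_\eta$ $(\eta\in U)$ for functions from $\lambda$ to $M$ with the following property. Suppose that $\xi\in U\cup\{\zeta\}$ and that $q'\leq q$ decides $\dot t_\eta(j)$ for all $\eta\in U\cap\xi$ and $j<\lambda$. Then $q'$ decides every $\PP_\xi$-name in $M$ for an element of $V$.
\end{lemma}
\begin{proof}
Let $\delta=M\cap\kappa$, and write $U$ as a continuous increasing union of sets $u_i$ $(i<\lambda)$ of size less than $\lambda$. Let $\mathcal D$ be the set of dense open subsets of $\PP_\zeta$ which belong to $M$. By $\diamondsuit(W)$, there are $s_i:u_i\times i\to M$ and $D_i\in\mathcal D$, for $i\in W$, such that
\begin{equation}\tag{D}\label{eq:D}
\begin{gathered}
\text{for all }t:U\times\lambda\to M\text{ and }D\in\mathcal D,\text{ there is an }i\in W\\
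\text{with }s_i=t\res(u_i\times i)\text{ and }D_i=D.
\end{gathered}
\end{equation}
This remains true in every $V[G_\eta]$. For given a name $\dot t$ and a condition, $\lambda$-closure provides a decreasing sequence of length $\lambda$ below that condition whose $i$th term decides $\dot t\res(u_i\times i)$, and we may apply \eqref{eq:D} in $V$ to the function so decided. By the closure of $M$, each $u_i$ and $s_i$ belongs to $M$.

\emph{Step 1: the conditions $r_i$.} We choose $r_i\in D_i\cap M$ by recursion on $i\in W$. Alongside them we define in $V[G_\eta]$, for each $\eta<\zeta$ and each sequence $\tau$ of length less than $\lambda$, a condition $x_\eta(\tau)\in\QQ_\eta$. Here $p(\eta)$ and $r_i(\eta)$ denote the values of these names.
\begin{enumerate}
\item[(i)] $x_\eta(\varnothing)=p(\eta)$. If $\tau$ has limit length $i$, then $x_\eta(\tau)=\bigcup_{j<i}x_\eta(\tau\res j)$.
\item[(ii)] Let $\tau$ have length $i+1$ with $i\in W$, and let $x=x_\eta(\tau\res i)$. If $r_i(\eta)$ extends $x$, then $x_\eta(\tau)=r_i(\eta)$. Otherwise $x_\eta(\tau)=x$.
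\item[(iii)] Let $\tau$ have length $i+1$ with $i\notin W$, and let $x=x_\eta(\tau\res i)$. If $\eta\in u_i$ and some condition of height $\hgt(x)+1$ extends both $x$ and $\tau(i)$, then $x_\eta(\tau)$ is the $\lhd$-least such condition. Otherwise $x_\eta(\tau)=x$.
\end{enumerate}
For $\tau$ of length $i$, this definition refers only to those $r_j$ with $j<i$. If moreover $\eta\notin u_i$, then $x_\eta(\tau)$ does not depend on the entries of $\tau$.

Suppose that $i\in W$ and that $r_j$ has been chosen for $j\in W\cap i$. Let $p_i\in\PP_\zeta$ be a condition whose $\eta$th coordinate names $x_\eta(\tau)$, where $\tau=\langle s_i(\eta,j)\mid j<i\rangle$ if $\eta\in u_i$, and $\tau$ is any sequence of length $i$ otherwise. This coordinate is trivial outside $u_i\cup\supp(p)\cup\bigcup_{j\in W\cap i}\supp(r_j)$, so the support has size at most $\lambda$. The parameters $p$, $s_i$, $\langle u_j\mid j\leq i\rangle$ and $\langle r_j\mid j\in W\cap i\rangle$ all belong to $M$, so we may take $p_i\in M$. Choose $r_i\leq p_i$ in $D_i\cap M$. Note that $\supp(p)$ and $\supp(r_i)$ are subsets of $U$.

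\emph{Step 2: the requirement on $q$.} Let $q(\eta)$ be trivial for $\eta\notin U$. By recursion on $\eta\in U$, we will choose $\dot t_\eta$ and $q(\eta)$ so that
\begin{equation}\label{eq:requirement}
q\res\eta\Vdash\text{``$q(\eta)$ extends $x_\eta(\dot t_\eta\res i)$ for every $i<\lambda$''.}
\end{equation}
In particular, $q\leq p$. Suppose that this has been done below $\xi\leq\zeta$, and let $G_\xi$ be a generic filter containing $q\res\xi$. Say that $i\in W$ is \emph{correct below $\xi$} if $s_i(\eta,j)=t_\eta(j)$ for all $\eta\in u_i\cap\xi$ and $j<i$.

\begin{claim}\label{clm:correct}
If $i$ is correct below $\xi$, then $r_i\res\xi\in G_\xi$.
\end{claim}
\begin{proof}
Recall that a condition belongs to $G_\xi$ if and only if, for each $\eta<\xi$, the value of its $\eta$th coordinate belongs to the generic filter on $\QQ_\eta$. We verify this for $r_i\res\xi$ by induction on $\eta$. There is nothing to prove if $\eta\notin U$, so let $\eta\in U\cap\xi$. By the induction hypothesis $r_i\res\eta\in G_\eta$, so $r_i(\eta)$ extends $p_i(\eta)$. By correctness, $p_i(\eta)=x_\eta(t_\eta\res i)$. Hence $x_\eta(t_\eta\res(i+1))=r_i(\eta)$ by (ii). By \eqref{eq:requirement}, $q(\eta)$ extends $r_i(\eta)$, which therefore belongs to the generic filter.
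\end{proof}

\begin{claim}\label{clm:generic}
If $\xi\in U$, then every $\PP_\xi$-name in $M$ for an ordinal below $\kappa$ has value below $\delta$ in $V[G_\xi]$.
\end{claim}
\begin{proof}
Let $D\in\mathcal D$ be the set of $r$ such that $r\res\xi$ decides the name. Apply \eqref{eq:D} in $V[G_\xi]$ to any $t$ with $t(\eta,j)=t_\eta(j)$ for $\eta\in U\cap\xi$. We obtain an $i$ which is correct below $\xi$ and has $D_i=D$. By Claim \ref{clm:correct}, the value of the name is the one decided by $r_i\res\xi\in M$, so it belongs to $M\cap\kappa$.
\end{proof}

\emph{Step 3: meeting the requirement.} Let $\eta\in U$, and work in $V[G_\eta]$ with $q\res\eta\in G_\eta$. By Claim \ref{clm:generic}, $p(\eta)$ and all the $r_i(\eta)$ have height less than $\delta$. As $\cf(\delta)=\lambda$, so does every $x_\eta(\tau)$. Fix a trivialization $g^*$ of $f_\eta$ on $\delta+1$, and let $i_0$ be least with $\eta\in u_{i_0}$.

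We define $t_\eta(i)$ by recursion on $i<\lambda$. Write $x_i=x_\eta(t_\eta\res i)$ and $\alpha_i=\hgt(x_i)$, and put
$$R_i=\{\alpha_l\mid i_0\leq l<i\text{ and }l\notin W\}.$$
We will maintain that $\alpha_l<\alpha_{l+1}$ for each index $l$ occurring here, so that $R_i\subseteq\alpha_i$, and that $x_i\res R_i=g^*\res R_i$. These properties persist at limits. If $i<i_0$ or $i\in W$, let $t_\eta(i)=\varnothing$; then $R_{i+1}=R_i$ and there is nothing to check. Otherwise let
$$t_\eta(i)=g^*\res(R_i\cup\{\alpha_i\}).$$
This is a set of fewer than $\lambda$ finite objects built from ordinals below $\delta$. It therefore belongs to $V$, and so to $M$. There are three possibilities for $R_i$:
\begin{itemize}
\item it is empty or has a maximum;
\item $i$ is a limit ordinal above $i_0$, and $R_i$ is cofinal in $\alpha_i$;
\item $i=l+1$ for some $l\in W$ above $i_0$, and $\cf(R_i)=\cf(l)=\omega$.
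\end{itemize}
In each case Lemma \ref{lem:amalgam} applies. So by (iii), $x_{i+1}$ has height $\alpha_i+1$ and agrees with $g^*$ on $R_{i+1}$, as required.

The union $x=\bigcup_{i<\lambda}x_i$ trivializes $f_\eta$ on some $\alpha\leq\delta$, and it agrees with $g^*$ on the cofinal subset $\bigcup_iR_i$ of $\alpha$. By Lemma \ref{lem:cofinal}, $x-g^*\res\alpha$ is a coboundary. By Lemma \ref{lem:extend}, $x$ extends to a condition of height $\alpha+1$. Let $q(\eta)$ name such a condition and let $\dot t_\eta$ name $t_\eta$, using default values when $q\res\eta\notin G_\eta$. This secures \eqref{eq:requirement}.

\emph{Step 4: the conclusion.} Let $\xi$ and $q'$ be as in the statement, and let $\dot y\in M$ be a $\PP_\xi$-name for an element of $V$. In $V$, choose $t:U\times\lambda\to M$ such that $q'\Vdash\dot t_\eta(j)=t(\eta,j)$ for all $\eta\in U\cap\xi$ and $j<\lambda$. Apply \eqref{eq:D} to $t$ and to the set of $r$ such that $r\res\xi$ decides $\dot y$. For the resulting $i$, the condition $q'$ forces that $i$ is correct below $\xi$. By Claim \ref{clm:correct}, it forces that $r_i\res\xi\in G_\xi$, so it decides $\dot y$.
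\end{proof}

The lemma reduces the names in $M$ to the names $\dot t_\eta$. Each $\dot t_\eta$ depends only on coordinates below $\eta$, and this allows us to eliminate them by applying the lemma $\omega$ times.

\begin{proof}[Proof of Theorem \ref{thm:distributive}]
Let $p\in\PP_\zeta$, and let $\dot y$ name a $\lambda$-sequence of ordinals. Choose a suitable $M_0$ containing $p$ and $\dot y$, and put $q_{-1}=p$. Given a suitable $M_k\ni q_{k-1}$, let $q_k\leq q_{k-1}$ and $\langle\dot t^k_\eta\mid\eta\in M_k\cap\zeta\rangle$ be given by Lemma \ref{lem:onemodel}. Then choose a suitable $M_{k+1}$ containing $M_k$, $q_k$ and this sequence of names. Let $q$ be a lower bound of $\langle q_k\mid k<\omega\rangle$.

We claim that $q$ decides every $\dot t^k_\eta(j)$. If not, choose a counterexample $(k,\eta,j)$ with $\eta$ least. Then $q$ decides $\dot t^{k+1}_{\eta'}(j')$ for all $\eta'\in M_{k+1}\cap\eta$ and $j'<\lambda$. Since $\eta\in M_{k+1}$, the conclusion of Lemma \ref{lem:onemodel} for $M_{k+1}$ shows that $q$ decides every $\PP_\eta$-name in $M_{k+1}$ for an element of $V$. But $\dot t^k_\eta(j)$ is given by such a name, a contradiction.

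The conclusion of Lemma \ref{lem:onemodel} for $M_0$, with $\xi=\zeta$, now shows that $q$ decides $\dot y(j)$ for every $j<\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Consider an iteration as above of length $\zeta\leq\kappa^+$. Call $p\in\PP_\zeta$ \emph{determined} if $p\res\eta$ decides $p(\eta)$ for each $\eta\in\supp(p)$, and write $\bar p(\eta)\in H(\kappa)$ for the value decided.

Determined conditions are dense. For given $p_0$, Theorem \ref{thm:distributive} lets us choose $p_{k+1}\leq p_k$ deciding $p_k(\eta)$ for all $\eta\in\supp(p_k)$. Then $p_{k+1}\res\eta$ already decides $p_k(\eta)$, so the coordinatewise union of the $p_k$ is determined.

By induction on coordinates, determined conditions $p$ and $p'$ are equivalent if $\bar p=\bar p'$, and are compatible if $\bar p$ and $\bar p'$ agree on their common domain. Since $|H(\kappa)|=\kappa^\lambda=\kappa$, it follows that $\PP_\zeta$ has a dense subset of size at most $\kappa$ when $\zeta<\kappa^+$. It also follows that $\PP_{\kappa^+}$ has a dense subset of size at most $\kappa^+$ and, by the $\Delta$-system lemma, the $\kappa^+$-chain condition. Together with Theorem \ref{thm:distributive} and a count of nice names, this shows that $\PP_{\kappa^+}$ preserves cardinals and $\GCH$.

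A group $A$ on a subset of $\lambda$, together with an $f\in\ZZ^n(\kappa;A)$, is coded by a subset of $\kappa$. By the chain condition, every such pair in the final model appears at an intermediate stage, and at each intermediate stage there are at most $\kappa^+$ nice names for such pairs. By the usual bookkeeping, we may therefore arrange that every such $f$ is some $f_\eta$. The trivialization added at stage $\eta$ remains one in the final model. Every group of size less than $\aleph_n$ is isomorphic to one on a subset of $\lambda$, so this completes the proof.
\end{proof}

\subsection{All dimensions at once}

\begin{proof}[Proof of Theorem C]
Form the full-support iteration $\langle\dot{\mathbb S}_n\mid3\leq n<\omega\rangle$ in which $\mathbb S_n$ is the forcing of Theorem \ref{thm:single} if $n\in X$, and is $\mathrm{Add}(\omega_n,1)$ otherwise. In either case $\mathbb S_n$ is $\omega_{n-1}$-closed, adds no $\omega_{n-1}$-sequences, has a dense subset of size at most $\aleph_{n+1}$, and preserves cardinals and $\GCH$. In the second case it forces $\diamondsuit(S^n_{n-1})$, so Proposition \ref{prop:diamond} applies. Hence, immediately after stage $n$ and for nonzero $A$ with $|A|<\aleph_n$, we have $\HH^n(\omega_n;A)=0$ if and only if $n\in X$.

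The remainder of the iteration after stage $n$ is $\mathbb S_{n+1}$ followed by an $\omega_{n+1}$-closed forcing, so it adds no $\omega_n$-sequences. It therefore changes none of these groups, and cardinals and $\GCH$ are preserved below $\aleph_\omega$.

If $\aleph_{\omega+1}$ were collapsed, it would acquire cofinality at most $\omega_n$ for some $n$. A witnessing sequence would then appear by stage $n$, which is impossible. The whole iteration adds no $\omega$-sequences, so in the extension $2^{\aleph_\omega}=\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}$. It also has a dense subset of size at most $\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}$, so it preserves all larger cardinals, and $\GCH$ from $\aleph_{\omega+1}$ onward.

The remaining cases of the equivalence are theorems of $\ZFC$. The case $n=1$ is classical \cite[Thm.\ 3.5]{HW}, the case $n=2$ is Theorem A, and the case $n\geq3$ with $|A|\geq\aleph_n$ is part of Theorem B.
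\end{proof}

\section{Conclusion}\label{sect:conclusion}

We close with the bearing of these results on higher walks. In the model of Theorem C with $X=\omega\setminus3$, every $n$-coherent family on $\omega_n$ with $n\geq3$ and a codomain of size less than $\aleph_n$ is trivial. This applies to the fiber maps of Bergfalk's function $\rho^n_2$, for every ordertype-minimal $C$-sequence, and to any other coherent higher rho function with small codomain. So $\ZFC$ proves none of these to be nontrivial. This confirms, for $n\geq3$, a doubt expressed in \cite{LHM}.

\begin{remark}
For $n=2$ a witness exists, but $\rho^2_2$ is not one. For any order-$2$ $C$-sequence and any $\alpha\leq\beta<\gamma$,
$$\rho^2_2(\alpha,\beta,\gamma)=1+\rho_2(\alpha,\beta)-\rho_2(\alpha,\gamma).$$
Indeed, both sides vanish at the terminal inputs, where $\beta=\min(C_\gamma\setminus\alpha)$. At any other input, by \cite[Example 6.2]{HW}, the left-hand side equals either
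$$-1+\rho^2_2(\alpha,\beta,\eta)+\rho^2_2(\alpha,\eta,\gamma)\qquad\text{or}\qquad1-\rho^2_2(\alpha,\eta,\beta)+\rho^2_2(\alpha,\eta,\gamma),$$
where $\eta$ is the next output of the walk. The right-hand side satisfies both recursions, so the identity follows by induction on the finite tree $\mathrm{Tr}_2(+,\alpha,\beta,\gamma)$. The functions $-\rho_2(\,\cdot\,,\beta)$ therefore trivialize the fiber maps of $\rho^2_2$ modulo constant functions.
\end{remark}

Our proof of Theorem A is indirect, in that each family it considers is built from trivializations of the preceding ones.

\begin{question}
Under what hypotheses can a nontrivial $\Z$-valued $2$-coherent family on $\omega_2$ be defined directly from walks along a suitable $C$-sequence?
\end{question}

Theorem C concerns only the diagonal, while the models of Eskew and Hayut discussed in \cite[\S11]{HW} have $\HH^n(\omega_k;\Z)=0$ for finite $k>n>1$ and nonvanishing on the diagonal.

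\begin{question}
Relative to large cardinals, is it consistent that $\HH^n(\omega_k;\Z)=0$ for all $n\geq3$ and all $k<\omega$?
\end{question}

\end{document}
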